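# Minimal generating sets for the handlebody Torelli group and the Torelli group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Omori proved that for $g\ge3$ the handlebody subgroup of the Torelli group is normally generated in the handlebody group by one bounding pair map. We prove that this subgroup is finitely generated, and that its minimal number of generators is exactly $(7g^3+5g)/6$. We compute its abelianization, which proves a conjecture of Holden, and we show that the handlebody Johnson kernel is finitely generated for $g\ge4$. The method also gives the minimal number of generators of the full Torelli group in every genus $g\geq 3$, answering a question of Johnson.

## 1. Introduction

Let $V$ be a handlebody of genus $g$, let $\Sigma_g=\partial V$, and let $\Sigma=\Sigma_{g,1}$ be $\Sigma_g$ with an open disc removed. In the mapping class group $\mathcal M_{g,1}$ of $\Sigma$, let $\mathcal I_{g,1}$ be the Torelli group and $\mathcal H_{g,1}$ the group of classes that extend over $V$. Put $\mathcal{IH}_{g,1}=\mathcal I_{g,1}\cap\mathcal H_{g,1}$. We drop the index $1$ for the closed surface. We write $t_x$ for a Dehn twist, $[u,v]=uvu^{-1}v^{-1}$, and $\operatorname{rk}\Gamma$ for the minimal number of generators of a group $\Gamma$.

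A *handle* in a surface is an embedded one-holed torus. Fix disjoint handles $R_1,\dots,R_g\subset\Sigma$ and curves $a_i,b_i\subset R_i$ meeting once, with $a_i$ bounding a disc in $V$. Let $\theta$ be the genus one bounding pair map that pushes $R_1$ along $b_2$.

### Previous results

Building on work of Pitsch, Omori [O] proved that for $g\ge3$ the group $\mathcal{IH}_{g,1}$ is generated by the $\mathcal H_{g,1}$-conjugates of $\theta$. This is an infinite generating set.

Holden studied the Johnson homomorphism [Ho1] and the Birman–Craggs–Johnson (BCJ) homomorphism [Ho2] on $\mathcal{IH}_{g,1}$. She showed that the BCJ image has dimension $(7g^3+5g)/6$. She conjectured that this image is isomorphic to $H_1(\mathcal{IH}_{g,1};\mathbb F_2)$ for large $g$ [Ho2, Conjecture 1.1]. To my knowledge, finite generation was not known for $\mathcal{IH}_{g,1}$ or for its abelianization.

Johnson [J4] proved that the full Torelli group is finitely generated for $g\geq3$, with $\operatorname{rk}\mathcal I_3=35$ and $\operatorname{rk}\mathcal I_{3,1}=42$. He asked whether the lower bound $(4g^3-g)/3$ for $\operatorname{rk}\mathcal I_g$ is attained when $g\ge4$; see the discussion of [F, Problem 5.7]. Putman [P2] proved $\operatorname{rk}\mathcal I_g\le57\binom g3$, and work of Church and Putman [CP, Proposition 4.5] gives $\operatorname{rk}\mathcal I_{g,1}\le42\binom g3$. The Johnson kernel is finitely generated for $g\ge4$ by [EH] and [CEP].

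### New results

**Theorem A.** For $g\ge3$ the groups $\mathcal{IH}_{g,1}$ and $\mathcal{IH}_g$ are finitely generated, and
$$\operatorname{rk}\mathcal{IH}_{g,1}=\frac{7g^3+5g}{6},\qquad \operatorname{rk}\mathcal{IH}_{g}=\frac{7g^3-7g}{6}-1 .$$

The generators are explicit (§5.2). In particular, finitely many of Omori's conjugates suffice.

**Theorem B.** Let $g\ge3$, $r=\binom{2g}3-\binom g3$ and $r'=g(3g+1)/2$. Then
$$H_1(\mathcal{IH}_{g,1};\mathbb Z)\cong\mathbb Z^{r}\oplus(\mathbb Z/2)^{r'},\qquad H_1(\mathcal{IH}_{g};\mathbb Z)\cong\mathbb Z^{r-2g}\oplus(\mathbb Z/2)^{r'-1}.$$
The map $H_1(\mathcal{IH}_{g,1};\mathbb Z)\to H_1(\mathcal I_{g,1};\mathbb Z)$ is injective, and Holden's conjecture holds for all $g\ge3$.

**Theorem C.** For $g\ge4$, every subgroup of $\mathcal{IH}_{g,1}$ or $\mathcal{IH}_g$ that contains the commutator subgroup is finitely generated. In particular, the intersection of the handlebody group with the Johnson kernel is finitely generated.

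**Theorem D.** For $g\ge3$,
$$\operatorname{rk}\mathcal I_{g,1}=\frac{4g^3+5g+3}{3},\qquad \operatorname{rk}\mathcal I_g=\frac{4g^3-g}{3}.$$

The hypothesis $g\geq 3$ in Theorem A cannot be weakened to $g\ge2$. By Mess [M], separating twists that induce distinct homology splittings are independent in $H_1(\mathcal I_2)$, and separating meridians induce infinitely many splittings.

### Method

To a nonseparating curve $a$ we attach the group $K(a)$ of Torelli elements that fix $a$ and become trivial after surgery along $a$. In §3 we find a small generating set for $K(a)$. In §4 we prove that $K(c_0)\subset\langle K(c_1),K(c_2)\rangle$ whenever $c_0,c_1,c_2$ bound a pair of pants with connected complement. It follows that $\langle K(a_1),\dots,K(a_g)\rangle$ is normal in $\mathcal H_{g,1}$, so Omori's theorem applies.

The strategy of proving that a finitely generated subgroup is normal is Johnson's [J4]. We do not use his finite generation theorem.

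## 2. Preliminaries

Curves are simple and closed, and are usually taken up to isotopy. We use the change of coordinates principle and the cutting and Birman exact sequences as in [FM]. From now on $g\geq 3$.

### 2.1. Pushing a handle

Let $R\subset\Sigma$ be a handle, and let $S$ be obtained from $\Sigma$ by replacing $R$ with a disc. Put
$$\Delta(R)=\ker\big(\operatorname{Mod}(\Sigma\setminus\operatorname{int}R)\to\operatorname{Mod}(S)\big)\subset\mathcal M_{g,1}.$$
This disc-pushing group is naturally isomorphic to $\pi_1(UTS)$, where $UTS$ is the unit tangent bundle. The fibre corresponds to the central element $t_{\partial R}^{\pm1}$. The tangent lift $\tilde d$ of a smooth simple loop $d$ through the base vector corresponds to $t_{d'}t_{d''}^{-1}$, where $d',d''$ bound an annular neighbourhood of $d$ containing the disc. In particular, $\Delta(R)\subset\mathcal I_{g,1}$.

We use two standard facts about tangent lifts in $H_1(UTS)$; see [HJ]. The signs depend only on conventions.

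* **(W1)** $t_x(\eta)=\eta\pm\langle x,\eta\rangle\,\tilde x$, where $\langle\,,\rangle$ is the algebraic intersection number in $S$.
* **(W2)** The lifts of the oriented boundary curves of a subsurface $Y$ add up to $\pm\chi(Y)$ times the fibre.

### 2.2. Closed sets of curves

A *nonseparating pair* consists of two disjoint curves whose union does not separate. A *pants triple* consists of three curves bounding a pair of pants with connected complement. Three curves bounding a pair of pants form a pants triple as soon as two of them form a nonseparating pair.

A set $\Omega$ of unoriented nonseparating curves is *closed* if, whenever it contains two curves of a pants triple, it contains the third.

A *triangle* in a handle is a set of three curves meeting pairwise once. Fix disjoint handles $U_1,\dots,U_h$ in a connected oriented surface, with $h\ge2$. Call $\Omega$ *rich* if it contains two curves meeting once in every $U_j$, and a triangle in some $U_j$.

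**Lemma 2.1.** A rich closed set contains every nonseparating curve in every $U_j$.

*Proof.* Let $U\neq U'$ be two of the handles. Let $c_1,c_2,c_3\in\Omega$ be a triangle in $U$, and let $c_1',c_2',c_3'$ be a triangle in $U'$ with $c_1',c_2'\in\Omega$. We claim that $c_3'\in\Omega$.

After interchanging $c_1'$ and $c_2'$ if necessary, there is an orientation-reversing homeomorphism $\rho:U\to U'$ with $\rho(c_i)=c_i'$. Join $U$ to $U'$ by a band. The resulting subsurface can be identified with $U\cup U'$ glued by $\rho$ along an interval $I\subset\partial U$. Choose disjoint essential arcs $e_1,e_2,e_3\subset U$ with endpoints in $I$ and with $e_i\cap c_i=\emptyset$. Put $m_i=e_i\cup\rho(e_i)$.

Cutting $U$ along $e_i\cup c_i$ gives two annuli, one of which meets $\partial U$ only inside $I$. Its double is a pair of pants bounded by $c_i,c_i',m_i$. Cutting $U$ along $e_1\cup e_2\cup e_3$ gives two hexagons, one of which meets $\partial U$ only inside $I$. Its double is a pair of pants bounded by $m_1,m_2,m_3$.

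These are all pants triples, since each contains two homologically independent curves. So $\Omega$ contains $m_1$ and $m_2$, then $m_3$, and then $c_3'$.

Any two triangles of the Farey tessellation are joined by a chain of triangles sharing edges. The claim therefore shows that $\Omega$ contains all nonseparating curves of each $U'\ne U$. Now exchange the roles of $U$ and $U'$. ∎

## 3. The group $K(a)$

### 3.1. Definition and generators

Let $a\subset\Sigma$ be a nonseparating curve. Cut along $a$ and cap the two new boundary circles with discs centred at points $p$ and $q$. This gives a surface $S$ of genus $h=g-1\ge2$ with one boundary component.

Let $B(a)$ be the kernel of the map from the stabilizer of the oriented curve $a$ to $\operatorname{Mod}(S)$. Define
$$K(a)=B(a)\cap\mathcal I_{g,1}.$$
Then $fK(a)f^{-1}=K(f(a))$ for every mapping class $f$. The cutting sequence gives
$$B(a)/\langle t_a\rangle=G:=\ker\big(\operatorname{PMod}(S;p,q)\to\operatorname{Mod}(S)\big).$$
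Since $\langle t_a\rangle\cap\mathcal I_{g,1}=1$, we may regard $K=K(a)$ as a normal subgroup of $G$.

Choose a handle $R\supset a$. In $S$ it becomes a disc $D$ containing $p$ and $q$, and $\Delta:=\Delta(R)$ lies in $K$. Let $F=\pi_1(S\setminus p,q)\subset G$ be the point-pushing subgroup. By the Birman sequence, $G=\langle F,\Delta\rangle$. Using a segment from $q$ to a point $*\in\partial D$, identify $F$ with $\pi_1(S\setminus\operatorname{int}D,*)$. For $\delta\in\Delta$ and $u\in F$ we have $\delta u\delta^{-1}=\delta(u)$.

Choose disjoint handles $U_1,\dots,U_h\subset S\setminus D$ and curves $x_{2j-1},x_{2j}\subset U_j$ meeting once. Joining these to $*$ by disjoint tails gives simple loops $y_1,\dots,y_{2h}$ that meet only at $*$. We arrange that their ends occur at $*$, from left to right, in the order
$$1,2,1,2,\;3,4,3,4,\;\dots$$
Orient each $y_k$ from its left end to its right end. Let $z\in F$ be the loop along $\partial D$ that leaves $*$ to the right. As an element of $G$ it is $t_{\partial D}^{\pm1}$, so it also lies in $\Delta$. The loop
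$$w_j=y_{2j-1}\,y_{2j}^{-1}\,y_{2j-1}^{-1}\,y_{2j}$$
runs along a tail, around $\partial U_j$, and back.

The group $F$ is generated by $z$ and the $y_k$. The group $\Delta$ is generated by $z$ and $\delta_1,\dots,\delta_{2h}$, where $\delta_k$ is the product of opposite twists about the two curves that, together with $\partial D$, bound a regular neighbourhood of $y_k\cup\partial D$.

The map $\delta_k$ fixes $z$ and $y_k$. Each end of another loop $y_l$ crosses exactly one of the two twist curves, once. The end lies to the left of, between, or to the right of the two ends of $y_k$. The curve crossed, based at $*$ along that end, is respectively $y_kz$, $y_k$ or $zy_k$.

So, for a suitable choice of the sign of $\delta_k$, we have $\delta_k(y_l)=u\,y_l\,u'^{-1}$, where $u$ and $u'$ are the elements just listed for the initial and terminal ends of $y_l$. Explicitly, for $k<l$,
$$\delta_k(y_l)=z^{\epsilon}y_ky_ly_k^{-1}z^{-1},\qquad \delta_l(y_k)=y_lzy_kz^{-\epsilon}y_l^{-1},\qquad \delta_l^{-1}(y_k)=z^{-1}y_l^{-1}y_ky_lz^{\epsilon}. \tag{1}$$
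Here $\epsilon=0$ if $x_k$ and $x_l$ lie in the same handle, and $\epsilon=1$ otherwise.

The point push $y_k\in G$ lifts to
$$\hat y_k=(t_{m_k}t_{x_k}^{-1}t_a^{-1})^{\pm1}\in B(a), \tag{2}$$
where $m_k$ is the band sum of $a$ and $x_k$ along the tail.

The group $K$ is the normal closure $N$ of $\Delta$ in $G$. Indeed, $N\subset K$, and (1) shows that $G/N$ is an abelian group generated by the $y_k$. Let $b\subset R$ meet $a$ once. The map $f\mapsto f_*[b]-[b]$ is a homomorphism $B(a)\to[a]^\perp/[a]=H_1(S)$. It kills $t_a$ and $K$, and it sends the $\hat y_k$ to the basis $\pm[x_k]$. So it is injective on $G/N$, and $K=N$.

**Theorem 3.1.** The group $K(a)$ is generated by $\Delta$ together with:

* the elements $w_j$, for $1\le j\le h$;
* the elements $[y_k,z]$, for $1\le k\le 2h$;
* the elements $[y_k,y_l]$, for $k<l$ with $x_k,x_l$ in different handles;
* the single element $e=(y_1y_2)z(y_1y_2)^{-1}$.

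All these elements lie in $N=K$. The rest of this section proves that they generate.

### 3.2. Cosets

Let $L$ be any subgroup of $G$, and let $G$ act on $L\backslash G$ on the right. Call a coset *full* if $\Delta$ fixes it. If $\delta\in\Delta$ fixes a coset $v$, then $v\,\delta(u)=vu\delta^{-1}$ for all $u\in F$. Hence, for such $\delta$,
$$vu=vu'\iff v\,\delta(u)=v\,\delta(u'),\qquad\quad \delta\text{ fixes }vu\iff v\,\delta(u)=vu. \tag{3}$$

**Lemma 3.2.**

(a) If $v$ is fixed by $\delta_{2j-1}$, $\delta_{2j}$ and $w_jz$, then $vy_{2j-1}$ and $vy_{2j}$ are fixed by $\delta_{2j-1}$, $\delta_{2j}$ and $zw_j$.

In (b) and (c), suppose that $v$ is full and that $z$ fixes $vy_k$.

(b) For $l>k$, the element $\delta_l$ fixes $vy_k$ if and only if $[y_l^{-1},y_k]$ fixes $v$.

(c) Let $u$ be a word in loops $y_l$ that all belong to handles before that of $y_k$, or all to handles after it. Then $u$ fixes $v$ if and only if $u$ fixes $vy_k$.

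*Proof.* (a) Write $y,y',\delta,\delta',w$ for $y_{2j-1},y_{2j},\delta_{2j-1},\delta_{2j},w_j$. From (1),
$$\delta(wz)=y(zw)y^{-1},\qquad \delta'(wz)=y'(zw)y'^{-1},$$
$$\delta'^{-1}(y)=(wz)^{-1}y,\qquad \delta(y')=y'(zw)^{-1}.$$
By (3), the first line shows that $zw$ fixes $vy$ and $vy'$. The second line then shows that $\delta'$ fixes $vy$ and that $\delta$ fixes $vy'$. Finally, $\delta$ commutes with $y$, and $\delta'$ commutes with $y'$.

(b) Apply (3) to the third formula of (1).

(c) By (1), $\delta_k(u)$ is $(y_kz)u(y_kz)^{-1}$ or $(zy_k)u(zy_k)^{-1}$. Apply (3). ∎

**Lemma 3.3.** If $v$, $vy_1$ and $vy_3$ are full, then so is $vy_1y_3$.

*Proof.* We have $vy_3=v\,\delta_1(y_3)=vy_1y_3y_1^{-1}z^{-1}$. Hence $vy_3y_1=vy_1y_3$; call this coset $v'$. Next, $vy_1=v\,\delta_3(y_1)=v'z^{-1}y_3^{-1}$, so $z$ fixes $v'$. Since $\delta_k$ commutes with $y_k$, the two expressions for $v'$ show that $\delta_1$ and $\delta_3$ fix it.

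Let $l\ge4$. The element $[y_l^{-1},y_3]$ fixes $v$ by Lemma 3.2(b), so it fixes $vy_1$ by Lemma 3.2(c). By Lemma 3.2(b) at $vy_1$, the element $\delta_l$ fixes $v'$. In the same way, $[y_2^{-1},y_1]$ fixes $v$ and hence $vy_3$, so $\delta_2$ fixes $v'$. ∎

### 3.3. Arcs

An *arc* now means an isotopy class of embedded arcs in $S$ from $p$ to $q$. The group $G$ acts transitively on arcs. The stabilizer of the arc $\sigma_0\subset D$ is $\Delta$. Call an arc $\sigma$ *full* if its stabilizer $G_\sigma$ lies in $L$. Thus $u\sigma_0$ is full exactly when the coset $Lu$ is full.

Two arcs $\sigma,\sigma'$ are *adjacent* if they have representatives whose union is a nonseparating simple closed curve. Let $\gamma(\sigma,\sigma')$ be the isotopy class of this curve in the *unmarked* surface $S$, oriented along $\sigma'$.

By isotopy extension, $\gamma(\sigma,\sigma')$ is a complete invariant of the $G$-orbit of the pair $(\sigma,\sigma')$. The arcs $\sigma_0$ and $y_k\sigma_0$ are adjacent, and $\gamma_k:=\gamma(\sigma_0,y_k\sigma_0)$ is $x_k$ with some orientation. Hence
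$$\gamma(u\sigma_0,\,uy_k^{\pm1}\sigma_0)=\gamma_k^{\pm1}\qquad(u\in G). \tag{4}$$

For a full arc $\sigma$, put
$$\Omega(\sigma)=\{\gamma(\sigma,\sigma'):\sigma'\text{ is full and adjacent to }\sigma\}.$$
The curve $\gamma=\gamma(\sigma,\sigma')$ determines $\sigma'$ up to the action of $G_\sigma\subset L$. So an arc $\sigma'$ adjacent to $\sigma$ is full if and only if $\gamma\in\Omega(\sigma)$. In that case $\Omega(\sigma')$ depends only on $\sigma$ and $\gamma$, and we denote it by $\Omega(\sigma\gamma)$. It contains $\gamma^{-1}$.

**Lemma 3.4.** Let $\sigma$ be full, and let $\gamma,\gamma'\in\Omega(\sigma)$.

(a) If $\gamma,\gamma'$ form a nonseparating pair, then $\gamma'\in\Omega(\sigma\gamma)$.

(b) If $\gamma,\gamma'$ lie in a handle and meet once, then $\Omega(\sigma\gamma)$ contains the curve in that handle with homology class $[\gamma']-[\gamma]$.

(c) If $\gamma,\gamma'$ form a nonseparating pair, then $\Omega(\sigma)$ contains, with both orientations, all three curves of every pants triple that includes $\gamma$ and $\gamma'$.

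*Proof.* (a) By change of coordinates, some $\phi\in\operatorname{PMod}(S;p,q)$ takes $(\gamma,\gamma')$ to $(\gamma_1,\gamma_3)$. After composing with an element of $G$, we may also assume $\phi\sigma=\sigma_0$. Apply Lemma 3.3 to the subgroup $\phi L\phi^{-1}$, and use (4).

For (b) and (c) we use the following observation. Suppose $\gamma$ and $\gamma'$ are two cycles of an embedded theta graph, and that they traverse their common edge in the same direction. Isotope the graph so that this directed edge is $\sigma$ traversed backwards. Then the other two edges are arcs $\sigma',\sigma''$ with $\gamma(\sigma,\sigma')=\gamma$ and $\gamma(\sigma,\sigma'')=\gamma'$. So all three edges are full.

(b) The handle has a spine that is such a theta graph. The required curve is $\gamma(\sigma',\sigma'')$.

(c) First take a pair of pants lying to the left of $\gamma$ and to the right of $\gamma'$. One exists because $\gamma\cup\gamma'$ does not separate. It has a spine that is a theta graph as above.

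Regard $\sigma,\sigma',\sigma''$ as the vertices of a 3-cycle whose sides are labelled by the three boundary curves. Each of the six oriented boundary curves lies in $\Omega$ of some vertex. By (a), it can be carried along the two sides labelled by the other two curves. Those two sides connect all three vertices, so all six oriented curves lie in $\Omega(\sigma)$.

In particular, $\gamma^{\pm1}$ and $\gamma'^{\pm1}$ lie in $\Omega(\sigma)$. After reorienting, the same argument therefore applies to every pants triple that includes $\gamma$ and $\gamma'$. ∎

**Proposition 3.5.** Suppose that for some full arc $\sigma$ the set $\Omega(\sigma)$, with orientations forgotten, is rich. Then $L\supset K$.

*Proof.* Call such an arc *good*. By Lemma 3.4(c), the set $\Omega(\sigma)$ is closed. By Lemma 2.1 it contains every nonseparating curve in every $U_j$, and by Lemma 3.4(c) it contains them with both orientations.

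Let $\gamma\subset U_i$ be one of these curves. By Lemma 3.4(a), $\Omega(\sigma\gamma)$ contains all nonseparating curves in $U_j$ for $j\ne i$. It also contains $\gamma^{-1}$ and, by Lemma 3.4(b), a curve in $U_i$ meeting $\gamma$ once. So $\Omega(\sigma\gamma)$ is rich.

By (4), the nonempty set $\{u\in G:u\sigma_0\text{ is good}\}$ is thus invariant under right multiplication by each $y_k^{\pm1}$. It is also invariant under $\Delta$, so it is all of $G$. Hence $L$ contains every conjugate of $\Delta$. ∎

The proposition applies to any $h$ disjoint handles in $S$, since they can be isotoped off $D$.

### 3.4. Proof of Theorem 3.1

Let $L$ be generated by $\Delta$ and the listed elements, and let $o$ be the trivial coset. Then $o$ is full, and $z$ fixes each $oy_k$.

*Step 1: each $oy_k$ is full.* Let $x_k\subset U_j$. By Lemma 3.2(a), $oy_k$ is fixed by $\delta_{2j-1}$, $\delta_{2j}$ and $w_j$. Let $x_l$ lie in a later handle. Since $[y_k,y_l]\in L$,
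$$o\,\delta_k(y_l)=oy_ky_ly_k^{-1}z^{-1}=oy_l .$$
So $\delta_k$ fixes $oy_l$, and this holds for both indices $k$ belonging to $U_j$.

The elements $w_j$ and $y_kw_jy_k^{-1}$ fix $o$, so they fix $oy_l$ by Lemma 3.2(c). Lemma 3.2(a) now applies at $oy_l$ and shows that $zw_j$ fixes $oy_ly_k$. Since $w_j$ also fixes this coset, so does $z$. Therefore
$$o\,\delta_l(y_k)=oy_lzy_kz^{-1}y_l^{-1}=oy_ly_ky_l^{-1}=oy_k,$$
and $\delta_l$ fixes $oy_k$. This completes Step 1.

Thus every $\gamma_k$ lies in $\Omega(\sigma_0)$. By Lemma 3.4(c) and (4), every $oy_k^{-1}$ is full as well.

*Step 2: $oy_1y_2$ is full.* It is fixed by $z$ because $e\in L$. It is fixed by $\delta_1$ and $\delta_2$ by Lemma 3.2(a) at $oy_1$.

Let $l\ge3$. By Lemma 3.2(b), $oy_l^{-1}y_2y_l=oy_2$. We apply $\delta_1$ to this equation, using (3). The coset $o\,\delta_1(y_l^{-1})=oy_l^{-1}$ is fixed by $z$, so (1) gives
$$o\,\delta_1(y_l^{-1})=oy_1y_l^{-1}y_1^{-1}.$$
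Also $\delta_1(y_2y_l)=y_1y_2y_ly_1^{-1}z^{-1}$ and $\delta_1(y_2)=y_1y_2y_1^{-1}z^{-1}$. Cancelling $y_1^{-1}z^{-1}$, we obtain
$$oy_1\,y_l^{-1}y_2y_l=oy_1y_2 .$$
By Lemma 3.2(b) at $oy_1$, the element $\delta_l$ fixes $oy_1y_2$.

*Step 3.* The set $\Omega(y_1\sigma_0)$ contains $\gamma_1^{-1}$, and it contains $\gamma_2$ by Step 2. By Lemma 3.4(b) it contains the curve in $U_1$ of class $[\gamma_2]-[\gamma_1]$. By Lemma 3.4(a) it contains $\gamma_k$ for all $k\ge3$. So it is rich, and Proposition 3.5 gives $L=K$. ∎

## 4. Pairs of pants

**Theorem 4.1.** If $c_0,c_1,c_2$ is a pants triple in $\Sigma$, then $K(c_0)\subset\langle K(c_1),K(c_2)\rangle$.

*Proof.* Put $J=\langle K(c_1),K(c_2)\rangle$. We use §3 with $a=c_0$ and $L=J\cap K(c_0)$. In $S$, the pair of pants becomes an annulus containing one marked point, say $p$. We regard it as a thin neighbourhood of a nonseparating curve $c$ through $p$.

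Call an arc *short* if it meets $c$ only at $p$. We show that every short arc $\sigma$ is full.

The group $G_\sigma\cong\pi_1(UTS)$ pushes a small disc around $\sigma$. We take as base vector the tangent of $\sigma$ at $p$, which we may assume transverse to $c$. Call a smooth curve $d$ *admissible* if it contains $\sigma$ and meets $c$ only at $p$. Let $\Gamma\subset G_\sigma$ be generated by the elements $t_{d'}t_{d''}^{-1}$ of §2.1, for all admissible $d$.

*Step 1: $\Gamma\subset J$.* Let $d$ be admissible. A regular neighbourhood of $c\cup d$ is a handle in $S$ containing $p$ and $q$. Undoing the surgery turns it into a genus two subsurface $W\subset\Sigma$ with one boundary component, and $W$ contains $c_0,c_1,c_2$.

The curves $d',d'',\partial W$ bound a pair of pants. So $t_{d'}t_{d''}^{-1}$ lies in the kernel $\Pi$ of the map $\operatorname{Mod}(W)\to\operatorname{Mod}(\Sigma_2)$ that caps $\partial W$. It suffices to show that $\Pi\subset J$.

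Choose disjoint handles $R'\supset c_1$ and $R''\supset c_2$ in $W$. The disc-pushing group $\Pi$ is generated by $t_{\partial W}$ and the pushes along four simple nonseparating loops, two missing $R'$ and two missing $R''$.

For a loop missing $R'$, the two twist curves cobound a genus one surface containing $R'$. The push therefore lies in $\Delta(R')\subset K(c_1)$. The other two pushes lie in $\Delta(R'')\subset K(c_2)$. Finally,
$$t_{\partial W}=(t_{\partial W}t_{\partial R''}^{-1})\,t_{\partial R''}\in\Delta(R')\,\Delta(R'').$$

*Step 2: $\Gamma=G_\sigma$.* Fix an admissible curve $d_0$. The group $\pi_1(S,p)$ is generated by $d_0$, by $c$, and by simple loops that meet $c\cup d_0$ only at $p$ and have both ends in one fixed quadrant adjacent to $\sigma$. If $x$ is $c$ or one of these loops, then one of $x^{\pm1}d_0$ is homotopic to an admissible loop, by smoothing the junction.

So $\Gamma$ surjects onto $\pi_1(S,p)$. Since the fibre is central, $\Gamma$ contains $[G_\sigma,G_\sigma]$. It remains to show that the image of $\Gamma$ in $H_1(UTS)$ contains the fibre.

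Every curve meeting $c$ once is isotopic to an admissible curve, so its tangent lift lies in this image. Since $S$ has genus at least two, $c$ belongs to a pants triple in $S$. For each curve $x$ of this triple, choose a curve $d$ meeting each of $c$ and $x$ once. Then $t_x(d)$ also meets $c$ once, so (W1) shows that $\tilde x$ lies in the image. By (W2), so does the fibre.

*Step 3.* Steps 1 and 2 show that all short arcs are full. Fix a short arc $\sigma$. A nonseparating curve that is disjoint from $c$, or meets $c$ once, can be isotoped so that it contains $\sigma$ and touches or crosses $c$ only at $p$. The rest of the curve is then a short arc. So the curve, with some orientation, lies in $\Omega(\sigma)$.

Choose disjoint handles $U_1,\dots,U_h\subset S$ with $c\subset U_1$. Then $\Omega(\sigma)$ is rich, and Proposition 3.5 gives $L=K(c_0)$. ∎

## 5. Minimal generating sets

### 5.1. Generation by finitely many groups $K(x)$

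Put $c_*=t_{a_1}(b_1)$.

**Proposition 5.1.** We have
$$\mathcal{IH}_{g,1}=\langle K(a_1),\dots,K(a_g)\rangle,\qquad \mathcal I_{g,1}=\langle K(a_1),\dots,K(a_g),K(b_1),\dots,K(b_g),K(c_*)\rangle .$$

*Proof.* By Theorem 4.1, for any subgroup $J$ the set $\Omega_J=\{x:K(x)\subset J\}$ is closed.

Let $J=\langle K(a_1),\dots,K(a_g)\rangle$. An element of $B(a_i)$ is isotopic to the identity on the boundary of the handlebody obtained by cutting $V$ along a disc bounded by $a_i$. It therefore extends over $V$. So $J\subset\mathcal{IH}_{g,1}$.

A *meridian system* is a set of $g$ disjoint curves bounding discs that cut $V$ into a ball. Any two meridian systems in $\Sigma$ are related by isotopies and handle slides in $\Sigma$. For $\Sigma_g$ this is classical [OS, Proposition 2.4], and an isotopy across the deleted disc can be replaced by handle slides [OS, proof of Proposition 7.1].

A handle slide replaces a curve by the third curve of a pants triple whose other two curves belong to the system. So $\Omega_J$ contains $f(a_i)$ for all $i$ and all $f\in\mathcal H_{g,1}$. Hence $J$ is normal in $\mathcal H_{g,1}$. It contains $\theta\in\Delta(R_1)$, so $J=\mathcal{IH}_{g,1}$ by Omori's theorem.

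Now let $J$ be the second group in the statement. Let $\Omega_0$ be the set of all nonseparating curves in the handles $R_i$, and let $\Omega$ be the smallest closed set containing $\Omega_0$. By Lemma 2.1, $\Omega$ is the closure of any rich subset of $\Omega_0$. So $\Omega\subset\Omega_J$, and $J=\langle K(x):x\in\Omega\rangle$. We show that $\Omega$ is invariant under $\mathcal M_{g,1}$.

That group is generated by the twists about the $a_i$, the $b_i$, and curves $m$ of the following kind [FM, §4.4]. The curve $m$ forms a pants triple with $a_i$ and $a_j$ for some $i\ne j$. It meets each of $b_i,b_j$ once and misses the other handles.

The twists about the $a_i$ and $b_i$ preserve $\Omega_0$, and hence $\Omega$. For $t_m$, consider the rich set consisting of all $a_k,b_k$ and a triangle in a handle other than $R_i$ and $R_j$. The twist $t_m$ fixes all these curves except $b_i$ and $b_j$.

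The curve $b_i$ crosses the pair of pants in one arc from $a_i$ to $m$. The images of this arc under $t_m^{\pm1}$ and $t_{a_i}^{\pm1}$ (with the same sign) differ by one slide over the boundary component $a_j$. So $t_m^{\pm1}(b_i)$, $t_{a_i}^{\pm1}(b_i)$ and $a_j$ form a pants triple, and $t_m^{\pm1}(b_i)\in\Omega$. The same holds for $b_j$. Thus $t_m^{\pm1}\Omega\subset\Omega$.

So $J$ is normal in $\mathcal M_{g,1}$. It contains a genus one bounding pair map, and such a map normally generates $\mathcal I_{g,1}$ for $g\ge3$ [J1]. ∎

### 5.2. The generators

Order the set $\mathcal B=\{a_1,\dots,a_g,b_1,\dots,b_g\}$ as written, and place $c_*$ after it.

For each $i$, make the choices of §3.1 with $R=R_i$. Take the other $R_j$ as the handles $U_1,\dots,U_h$, and their curves $a_j,b_j$ as the $x_k$. For $x\in\mathcal B\cup\{c_*\}$ lying in $R_i$, Theorem 3.1 then gives generators of $K(x)$.

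**Lemma 5.2.** These generators satisfy
$$w_j\in\Delta(U_j),\qquad [y_k,z]\in K(x_k),\qquad [y_k,y_l]\in K(x_k)\cap K(x_l).$$

*Proof.* As an element of $K(x)$, the point push $w_j$ is $(t_mt_{\partial U_j}^{-1}t_x^{-1})^{\pm1}$, where $m$ is a band sum of $x$ and $\partial U_j$. This becomes trivial when $U_j$ is replaced by a disc.

By (2), $\hat y_k\in B(x)\cap B(x_k)$. Let $x_k$ and $x_l$ lie in different handles. Then $z$ and $\hat y_l$ fix the oriented curve $x_k$, so they normalize $B(x_k)$. Hence $[\hat y_k,z]$ and $[\hat y_k,\hat y_l]$ lie in $B(x)\cap B(x_k)$.

Both commutators lie in $\mathcal I_{g,1}$, because all the twist curves involved have pairwise algebraic intersection zero. They are therefore the elements $[y_k,z]$ and $[y_k,y_l]$ of $K(x)$, and they lie in $K(x_k)$. The argument for $x_l$ is symmetric. ∎

We define an element $s_E\in\mathcal I_{g,1}$ for each subset $E\subset\mathcal B$ with $|E|\le3$.

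1. If $E=\{a_i,b_i\}$, then $s_E=t_{\partial R_i}$. If $E=\{a_i,b_i,x_k\}$, then $s_E=\delta_k\in\Delta(R_i)$.
2. Suppose $E$ is nonempty and its curves lie in different handles. Let $x$ be its least element. According as $E$ is $\{x\}$, $\{x,x_k\}$ or $\{x,x_k,x_l\}$, let $s_E$ be the generator $e$, $[y_k,z]$ or $[y_k,y_l]$ of $K(x)$.
3. Let $s_\emptyset$ be the generator $e$ of $K(c_*)$.

Let $\mathcal X$ be the family of all the $s_E$. Let $\mathcal Y$ be the subfamily for which $E$ contains some $a_i$. Then
$$|\mathcal X|=\sum_{n=0}^3\binom{2g}n=\frac{4g^3+5g+3}3,\qquad |\mathcal Y|=\sum_{n=0}^3\left[\binom{2g}n-\binom gn\right]=\frac{7g^3+5g}6 .$$

**Theorem 5.3.** The families $\mathcal X$ and $\mathcal Y$ are generating sets of minimal cardinality for $\mathcal I_{g,1}$ and $\mathcal{IH}_{g,1}$ respectively.

*Proof.* The elements of type 1 generate $\mathcal D=\langle\Delta(R_1),\dots,\Delta(R_g)\rangle\subset\mathcal{IH}_{g,1}$.

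Let $x\in\mathcal B\cup\{c_*\}$. By Lemma 5.2, each generator of $K(x)$ in Theorem 3.1 either lies in $\mathcal D$, or lies in $K(x')$ for some $x'<x$, or is one of the elements $s_E$ chosen from $K(x)$.

By induction on $x$, the group $\langle\mathcal Y\rangle$ contains every $K(a_i)$, and $\langle\mathcal X\rangle$ contains $K(x)$ for every $x\in\mathcal B\cup\{c_*\}$. Proposition 5.1 now gives generation.

The BCJ homomorphism maps $\mathcal I_{g,1}$ onto an $\mathbb F_2$-vector space of dimension $\sum_{n\le3}\binom{2g}n=|\mathcal X|$ [J3]. So it sends $\mathcal X$ to a basis, and hence sends $\mathcal Y$ to a linearly independent family. This gives both lower bounds. ∎

The proof also shows that the BCJ homomorphism is injective on $H_1(\mathcal{IH}_{g,1};\mathbb F_2)$. This is Holden's conjecture.

### 5.3. Closed surfaces

The surjections $\mathcal I_{g,1}\to\mathcal I_g$ and $\mathcal{IH}_{g,1}\to\mathcal{IH}_g$ both have kernel $\pi_1(UT\Sigma_g)$, which is generated by $2g+1$ elements. Hence
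$$\dim H_1(\mathcal I_g;\mathbb F_2)\ge|\mathcal X|-2g-1,\qquad \dim H_1(\mathcal{IH}_g;\mathbb F_2)\ge|\mathcal Y|-2g-1. \tag{5}$$
To finish Theorems A and D, it suffices to discard $2g+1$ generators of type 1.

Let $\bar\Delta_k$ be the image of $\Delta(R_k)$ in $\mathcal I_g$. Suppose two curves $x,x'\subset\Sigma_g$ cobound a subsurface made of a planar surface and the handles $R_k$, $k\in I$. Then
$$t_xt_{x'}^{-1}\in\langle\bar\Delta_k:k\in I\rangle .$$
To see this, pass from $x$ to $x'$ by sliding over one handle at a time. Consecutive curves bound a pair of pants with some $\partial R_k$, and the resulting product telescopes.

Let $x\in\mathcal B$ lie in $R_j$, with $j\neq i$. The two twist curves of $s_{\{a_i,b_i,x\}}$ have $R_i$ on one side, and all the $R_k$ with $k\ne i,j$ on the other. So in $\mathcal I_g$,
$$s_{\{a_i,b_i,x\}}\in\langle\bar\Delta_k:k\ne i,j\rangle .$$
Similarly, $t_{\partial R_1}t_{\partial R_2}^{-1}\in\langle\bar\Delta_k:k\ge3\rangle$.

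We can therefore discard $s_{\{a_2,b_2,a_1\}}$ and $s_{\{a_2,b_2,b_1\}}$, and then all $2g-1$ generators of $\Delta(R_1)$. This proves Theorems A and D. ∎

## 6. The abelianization

We first show that $2[t_{\partial R_i}]=0$ in $H_1(\mathcal{IH}_{g,1})$. This is the analogue of a fact proved by Johnson for the Torelli group [J5].

Choose $j,k$ with $i,j,k$ distinct, and let $f=s_{\{a_j,b_j,a_k\}}\in\mathcal{IH}_{g,1}$. Its twist curves miss $R_i$ and cobound a subsurface of Euler characteristic $-2$ disjoint from $R_i$. By (W1) and (W2), conjugation by $f$ acts on $H_1(\Delta(R_i))$ by
$$\eta\longmapsto\eta\pm2\langle a_k,\eta\rangle[t_{\partial R_i}].$$
Conjugation by $f$ is trivial on $H_1(\mathcal{IH}_{g,1})$. Taking $\eta=\tilde b_k$ proves the claim.

The family $\mathcal Y$ has $r$ members with $|E|=3$ and $r'$ members with $|E|\le2$. Each of the latter is a product of $\mathcal H_{g,1}$-conjugates of twists $t_{\partial R_i}^{\pm1}$, so its class is killed by $2$. We obtain a surjection
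$$\mathbb Z^r\oplus(\mathbb Z/2)^{r'}\longrightarrow H_1(\mathcal{IH}_{g,1}). \tag{6}$$

The Johnson homomorphism $\tau:\mathcal I_{g,1}\to\bigwedge^3H_1(\Sigma)$ is surjective and equivariant, and it kills separating twists [J2]. So it kills every $s_E\in\mathcal X$ with $|E|\le2$. It must then send the $\binom{2g}3$ remaining generators to a basis.

Suppose an element of $\mathbb Z^r\oplus(\mathbb Z/2)^{r'}$ maps to zero in $H_1(\mathcal I_{g,1})$. Applying $\tau$ shows that its first component vanishes. Applying the BCJ homomorphism then shows that its second component vanishes. So (6) is an isomorphism, and $H_1(\mathcal{IH}_{g,1})\to H_1(\mathcal I_{g,1})$ is injective.

Of the generators discarded in §5.3, $2g$ have $|E|=3$ and one has $|E|=2$. So $H_1(\mathcal{IH}_g)$ is a quotient of $\mathbb Z^{r-2g}\oplus(\mathbb Z/2)^{r'-1}$. Its free rank is at least $r-2g$, because $H_1(UT\Sigma_g)$ has free rank $2g$. The kernel of the quotient map therefore lies in the torsion summand, and it is trivial by (5). This proves Theorem B. ∎

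## 7. The commutator subgroup

Let $g\ge4$. We follow the method of Ershov–He [EH] and Church–Ershov–Putman [CEP], which Theorems A and B make available here. It rests on the following criterion, a combination of [BNS, Theorem B1] and [KMM, Lemma 1.9].

> Let $\Gamma$ be finitely generated. Suppose that for each nonzero homomorphism $\chi:\Gamma\to\mathbb R$ there is a finite generating set on which $\chi$ is nowhere zero and whose commutation graph is connected. Then $[\Gamma,\Gamma]$ is finitely generated.

In the commutation graph, two elements are joined when they commute. Let $\mathcal C$ be the set of $\mathcal H_{g,1}$-conjugates of $\theta^{\pm1}$.

**Lemma 7.1.** The commutation graph of $\mathcal C$ is connected.

*Proof.* As in [P1], we show that generators of $\mathcal H_{g,1}$ preserve one component.

Let $\lambda$ be an arc in $\Sigma\setminus\bigcup_k\operatorname{int}R_k$ joining two different handles $R_i$ and $R_j$. Let $W_\lambda$ be a regular neighbourhood of $R_i\cup\lambda\cup R_j$. Extend $\lambda$ inside $R_j\setminus a_j$ to either side of $b_j$, and let $b'$ be the resulting band sum of $\partial R_i$ and $b_j$.

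Then $t_{b_j}t_{b'}^{-1}$ is supported in $W_\lambda$. It lies in $\mathcal C$, because it is conjugate to $\theta^{\pm1}$ by a homeomorphism permuting $a_1,\dots,a_g$.

Since $g\ge4$, some $W_\mu$ is disjoint from $W_\lambda$. So all elements of $\mathcal C$ supported in $W_\lambda$ lie in one component $C(\lambda)$. Suppose $\lambda$ and $\lambda'$ are disjoint and share exactly one handle $R_j$. Extending them to opposite sides of $b_j$ gives commuting elements, so $C(\lambda)=C(\lambda')$.

Let $\lambda_0$ be the standard arc from $R_1$ to $R_2$, and put $C=C(\lambda_0)$. Let $\mathcal N$ be the stabilizer of $\bigcup R_k$ in $\mathcal H_{g,1}$. It is generated by maps supported in single handles and by half twists exchanging consecutive handles. Each of these preserves $W_{\lambda_0}$, or moves $\lambda_0$ to a disjoint arc from $R_1$ to $R_3$. So $\mathcal N$ preserves $C$.

Since $\mathcal N$ is transitive on the arcs, $C(\lambda)=C$ for all $\lambda$. Hence every element of $\mathcal H_{g,1}$ supported off some $W_\lambda$ also preserves $C$.

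By Suzuki [S], $\mathcal H_g$ is generated by maps preserving $\bigcup R_k$ and by slides supported in $W_{\lambda_0}$. The kernel of $\mathcal H_{g,1}\to\mathcal H_g$ is generated by $t_{\partial\Sigma}$ and by pushes along simple loops that enter only one handle. So $\mathcal H_{g,1}$ has a generating set preserving $C$, and $C=\mathcal C$. ∎

*Proof of Theorem C.* By Theorem A, Omori's theorem and Lemma 7.1, there is a finite generating set $\mathcal F\subset\mathcal C$ of $\mathcal{IH}_{g,1}$ with connected commutation graph.

Let $\mathcal H^+\subset\mathcal H_{g,1}$ be the subgroup acting on $H_1(V)$ with determinant $1$. Its image in $\operatorname{Sp}_{2g}(\mathbb Z)$ is $\operatorname{Sym}_g(\mathbb Z)\rtimes\operatorname{SL}_g(\mathbb Z)$, where $\operatorname{Sym}_g$ denotes symmetric matrices. This follows from a result of Birman; see [O, Lemma 3.1]. The image is Zariski dense in the irreducible variety $\operatorname{Sym}_g(\mathbb R)\rtimes\operatorname{SL}_g(\mathbb R)$.

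The half rotation of $R_1$ has determinant $-1$ and commutes with $\theta$. So $\mathcal H^+$ acts transitively on $\mathcal C$ up to inversion.

Let $\chi:\mathcal{IH}_{g,1}\to\mathbb R$ be nonzero. By §6, $\chi$ factors through $\tau$. So for each $s\in\mathcal F$, the function $f\mapsto\chi(fsf^{-1})$ on $\mathcal H^+$ is a polynomial in the symplectic matrix of $f$. It is not identically zero, because $\mathcal C$ generates $\mathcal{IH}_{g,1}$.

By irreducibility, some $f\in\mathcal H^+$ makes all these finitely many functions nonzero. The generating set $f\mathcal Ff^{-1}$ then satisfies the criterion for $\chi$.

Thus the commutator subgroup of $\mathcal{IH}_{g,1}$ is finitely generated. So is its image, the commutator subgroup of $\mathcal{IH}_g$. Both abelianizations are finitely generated, so every intermediate subgroup is finitely generated. ∎
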